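# Reasonable bounds in Szemerédi's theorem for planar configurations in general position

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every finite set $W\subseteq\mathbb Z^2$ with no three points on a line, a subset of $[N]^2$ containing no homothetic copy of $W$ has density at most $1/\log_C N$. Here $\log_C$ is the $C$-fold iterated logarithm and $C$ depends only on $W$. This answers a question of Gowers for planar configurations of arbitrary size in general position. The main ingredient is a quantitative local inverse theorem for directional Gowers norms along any number of distinct directions in the plane. We combine it with a regularity and counting argument on atoms, which resembles work of Terry and Wolf on sets of bounded $\mathrm{VC}_2$-dimension.

## 1. Introduction

Analytic proofs of density theorems usually have two halves. One first finds a norm that controls the number of copies of a configuration, and one then describes the functions on which this norm is large. For arithmetic progressions both halves were supplied by Gowers [7]. In higher dimensions the first half is routine. The second has been the main obstacle to good bounds in the following theorem of Furstenberg and Katznelson [6].

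**Theorem 1.1 (Multidimensional Szemerédi theorem).** *Let $W\subseteq\mathbb Z^D$ be finite. If $A\subseteq[N]^D$ contains no set $p+dW$ with $d\ge1$, then $|A|=o(N^D)$.*

The original proof gives no bound, and the proofs by hypergraph regularity [8, 18] give savings of inverse Ackermann type. A bound is called *reasonable* if it saves a fixed iterate of the logarithm. Gowers has repeatedly asked the following question (see [7, 19]), and Graham [9] raised the case of square grids.

**Question 1.2.** *Does Theorem 1.1 hold with reasonable bounds?*

Shkredov [23] gave a positive answer for three points in the plane, and his bound was greatly improved by Jaber, Liu, Lovett, Ostuni and Sawhney [12]. Peluse [19] treated a four-point L-shape in $\mathbb F_p^n\times\mathbb F_p^n$. Prendiville [21] treated configurations with more degrees of freedom, such as squares that may be rotated. Peluse's survey [20] records that in the integers no reasonable bound was known for any genuinely multidimensional configuration of four points, and we have found none in the later literature.

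Our main result allows any number of points. A *grid* of *side* $L$ and *step* $q\geq 1$ is a set $t_0+q[L]^n\subseteq\mathbb Z^n$. We write $\exp_C$ for the $C$-fold iterated exponential.

**Theorem 1.3 (Many copies on a long grid).** *Let $W\subseteq\mathbb Z^2$ be finite, with no three points on a line. There is $C=C(W)$ such that the following holds for all $\alpha\in(0,1/2)$ and $N\ge\exp_C(1/\alpha)$.*

*If $A\subseteq[N]^2$ has density at least $\alpha$, then some grid of side $L\ge N^{1/\exp_C(1/\alpha)}$ contains at least $\alpha^CL^3$ sets $p+dW\subseteq A$ with $d\ge1$.*

**Corollary 1.4 (Reasonable bounds in general position).** *For such $W$ and all large $N$, a subset of $[N]^2$ containing no set $p+dW$ with $d\ge1$ has size at most $N^2/\log_CN$.*

This applies, for example, to the vertex set of any strictly convex lattice polygon. The relevant norms are the following, where $\Delta_hF(p)=F(p)\overline{F(p+h)}$.

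**Definition 1.5 (Directional norm).** For $F:\mathbb Z^D\to\mathbb C$ supported on a box of side $O(N)$ and non-zero $v_1,\dots,v_k\in\mathbb Z^D$, let
$$\|F\|_{v_1,\dots,v_k}^{2^k}=N^{-D-k}\sum_{p\in\mathbb Z^D}\sum_{h\in\mathbb Z^k}\Delta_{h_1v_1}\cdots\Delta_{h_kv_k}F(p).$$

Austin [1] studied the functions for which such norms are extremal or nearly so, and treated an ergodic counterpart of the case of three directions in [2]. Milićević [17] formulated an inverse conjecture over finite fields and proved it for a family of norms combining box norms with Gowers norms. We prove the following.

**Theorem 1.6 (Local inverse theorem).** *Let $k\ge2$, let $v_1,\dots,v_k\in\mathbb Z^2$ be pairwise linearly independent, and let $\ell_i$ be a non-zero linear form vanishing on $v_i$. There is $C$ such that the following holds for $\delta\in(0,1/2)$, $\kappa=1/\exp_C(1/\delta)$ and $N\ge1/\kappa$.*

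*Let $F:[N]^2\to\mathbb C$ be $1$-bounded with $\|F\|_{v_1,\dots,v_k}\ge\delta$. Then all but a proportion $N^{-\kappa}$ of $[N]^2$ can be partitioned into grids of side at least $N^\kappa$ in such a way that the grids $\Gamma$ with*
$$\sup_{|a_1|,\dots,|a_k|\le1}\Big|\mathbb E_{p\in\Gamma}F(p)\prod_{i=1}^ka_i(\ell_i(p))\Big|\ge\kappa$$
*cover at least $\kappa N^2$ points.*

**Perspectives.** We do not answer Question 1.2 in full. A collinear triple gives a norm with a repeated direction, and the functions $e(\xi(y)x)$ with $\xi$ random show that Theorem 1.6 then fails. Thus $[m]^2$ is not covered for $m\ge3$, and neither is dimension three. We have not tried to optimise $C$.

**Overview of the argument.** Our regularity and counting argument resembles the work of Terry and Wolf [25] on sets of bounded $\mathrm{VC}_2$-dimension in $\mathbb F_p^n$. They measure uniformity by a local semi-norm in which each summand is confined to an atom of its own. They show that every set is locally uniform on most atoms of a suitable factor, and then count configurations as though the labels of the atoms were independent. Section 5 has a similar outline, with atoms cut out by colourings of linear forms. The resulting product model appears for corners in work of Mandache [16] and Berger [3].

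For Theorem 1.6, suppose that $F=\prod_i a_i\circ\ell_i$. Differencing reveals the derivatives of $a_1$ of order $k-1$, and the task is to integrate them. One integration amounts to factorising a family of positive operators $K_t$ while keeping control of the dependence on $t$. Two things can go wrong: eigenvalues may coincide, and each eigenvector has an arbitrary phase.

We separate the eigenvalues by a random perturbation built from the same factorisation with one parameter fewer. We then compare phases through box averages in which, as in [25], each variable has its own cell. Randomised separation of eigenvalues is used for the ordinary Gowers norms by Candela, González-Sánchez and Szegedy [5].

**Outline of the paper.** Section 2 contains background. Section 3 proves the factorisation theorem. Sections 4 and 5 prove Theorems 1.6 and 1.3, respectively. Two technical lemmas are deferred to the appendices.

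**Notational conventions.** We write $\mathbb T=\mathbb R/\mathbb Z$, $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$. For $\mathbb T$-valued $\varphi$, let $\nabla_h\varphi(t)=\varphi(t+h)-\varphi(t)$. Complex conjugation is $\mathcal C$, the unit vectors are $e_i$, and $t_{-i}$ is $t$ without its $i$th coordinate. Norms, inner products and integral operators on finite sets use the uniform probability measure. In particular, the $L^2$ norm of a kernel is its Hilbert–Schmidt norm.

Implied constants may depend on the dimensions, the directions and $W$. A quantity is *tame* if it is at most $\exp_{O(1)}(1/\varepsilon)$, where $\varepsilon$ is the least parameter in the statement under discussion. A positive quantity is *substantial* if its reciprocal is tame. Parameters chosen "sufficiently small" are always substantial, and $N$ always exceeds a suitable tame quantity.

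Tame functions will be composed only $O(1)$ times. Whenever a step is repeated tamely many times, the same parameters are used in every repetition.

## 2. Background on tilings and uniformity norms

We identify a grid of side $L$ with $[L]^n$ when convenient.

**Definition 2.1 (Tiling).** A *tiling* of a box with sides comparable to $N$ is a family of disjoint grids in it, called *tiles*, which have side at least $N^c$ and cover all but a proportion $N^{-c}$ of the box, for some substantial $c$. Proportions of tiles are weighted by size.

Refining a tiling tamely many times gives a tiling, since the exponents essentially multiply. By cutting tiles of side $L$ into tiles of side $\lfloor\sqrt L\rfloor$, we may assume that all tiles have diameter at most $N^{1-c}$. We may then discard the tiles that cross any of tamely many given hyperplanes. We may also tile $[N]$ by progressions with the step and length of a given tile. The point $[N]^0$ is regarded as a tile of step $1$ and side $\lfloor\sqrt N\rfloor$.

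**Lemma 2.2 (Directional norms control averages).** *Let $m\ge2$, let $\ell:\mathbb Z^{D'}\to\mathbb Z^D$ be linear of rank $D$, and let $u_1,\dots,u_m\notin\ker\ell$. Let $F$ be $1$-bounded and supported on a box of side $O(N)$. Let $G_j$ be $1$-bounded and invariant under translation by $u_j$. Then for every convex set $\Omega$ of diameter $O(N)$,*
$$N^{-D'}\Big|\sum_{z\in\Omega\cap\mathbb Z^{D'}}F(\ell z)\prod_jG_j(z)\Big|\ll\|F\|_{\ell u_1,\dots,\ell u_m}^c+N^{-c}$$
*for a constant $c>0$.*

*Proof.* Replace $z$ by $z+\sum_j t_ju_j$ in the summand and average over $t_j\in[\eta N]$. This costs $O(\eta)$. The Gowers–Cauchy–Schwarz inequality in the $t_j$ removes the $G_j$ and leaves the sum in Definition 1.5 with Fejér weights on the $h_j$. For fixed $h_j$, the sum over the other variables is non-negative. The weights can therefore be removed one at a time, each at the cost of a factor $O(1/\eta)$. Now optimise $\eta$. ∎

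When $D=1$, the same positivity shows that the norm in Lemma 2.2 is $O(\|F\|_{U^m})$, where $\|F\|_{U^m}=\|F\|_{1,\dots,1}$.

Our one deep input is the following consequence of the theorem of Leng, Sah and Sawhney [15, Theorem 1.2].

**Theorem 2.3 (Inverse theorem for $U^{s+1}$).** *If $f:[N]\to\mathbb C$ is $1$-bounded and $\|f\|_{U^{s+1}}\ge\delta$, then $|\mathbb E_x f(x)\overline{\Phi(g(x)\Lambda)}|$ is substantial for some polynomial sequence $g$ on a filtered nilmanifold $G/\Lambda$ of degree $s$. The dimension and complexity of $G/\Lambda$ and the Lipschitz norm of $\Phi$ are tame.*

The next lemma is a multidimensional form of an argument of Green and Tao [10].

**Lemma 2.4 (Nilsequences are locally constant).** *Let $\Phi$ and $g$ be as above, let $\ell:\mathbb Z^n\to\mathbb Z$ be affine, and let $\varepsilon>0$. There is a tiling of $[N]^n$ on each tile of which $\Phi(g(\ell t)\Lambda)$ varies by at most $\varepsilon$.*

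*Proof.* Let $P$ be a real polynomial of degree $j\geq1$ on $\mathbb Z^n$. By simultaneous recurrence [22], there is $q\le\sqrt N$ such that $\|q^j\beta\|\ll N^{-c}$ for every top coefficient $\beta$ of $P$. On tiles of step $q$ and side $N^{c'}$, the top part of $P$ is an integer polynomial plus $O(N^{-c/2})$. By induction on $j$, there is a tiling on whose tiles $P$ is the sum of an integer polynomial of degree at most $j$, a constant in $[0,1)$, and an error $O(N^{-c''})$.

Let $X_1,\dots,X_d$ be the Mal'cev basis. Polynomial maps into $G$ form a group. They are exactly the maps whose $j$th coordinate is a polynomial of degree at most the level of $X_j$, for every $j$ [11, §6].

Apply the first paragraph to each coordinate of $g\circ\ell$ in turn. At stage $j$ it gives an integer polynomial $m$ on each tile, and we multiply on the right by $\exp(-m(t)X_j)\in\Lambda$. This subtracts $m$ from the $j$th coordinate and fixes the earlier ones. After $d$ stages, all coordinates are bounded and vary by at most $N^{-c}$ on each tile, with $c$ substantial. On bounded coordinates the metric is at most a tame multiple of the coordinate distance [11, Appendix A], [14, Appendix B]. The lemma follows. ∎

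## 3. Covariant sections and covariant fields

### 3.1. Definitions and basic properties

A *system* is a finite set $X$ with commuting permutations $T_1,\dots,T_n$. Products of systems carry the diagonal action. A *section* is a function $f(z;t)$ on $X\times[N]^n$. A *field* is a section on $X\times X$, regarded as a family of operators $K_t$ on $L^2(X)$. A *scalar* is a section on a one-point system.

**Definition 3.1 (Covariance).** A function of $(x,s)\in[N]^2$ is *split* if it is a convex combination of functions $a(x)b(x+s)$ with $|a|,|b|\le1$. A section $f$ is *covariant in direction $i$* if
$$(x,t_i)\mapsto f(T_i^xz;t)$$
is split for all $z$ and $t_{-i}$. It is *covariant* if it is $1$-bounded and covariant in every direction, and *$R$-covariant* if $f/R$ is covariant.

It is *almost covariant* if for every $\zeta>0$ it is uniformly within $\zeta$ of an $R$-covariant section, with $R$ tame in terms of $\zeta$ and the ambient parameters.

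Covariance is preserved by convex combinations, products, conjugation, composition with the $T_j$, and fixing a coordinate of $t$. It is also preserved by averaging over a factor of a product system, and hence by composing fields, applying fields to sections, and taking traces. It passes to subgrids of step $q$, with $T_i$ replaced by $T_i^q$. A $1$-bounded section that depends on $(z,t_i)$ only through $z$, or only through $T_i^{t_i}z$, is covariant in direction $i$.

**Lemma 3.2 (Correlation gives a large box average).** *Let $f$ be covariant in direction $i$, and let $g$ be any section, extended by zero. Suppressing $t_{-i}$ in the arguments,*
$$|\langle g,f\rangle|^4\ll\mathbb E_{z,t_{-i}}\mathbb E_{x^0,x^1\in[N]}\Big|\mathbb E_{y\in[2N]}\,g(T_i^{x^0}z;y-x^0)\overline{g(T_i^{x^1}z;y-x^1)}\Big|^2 .$$

*Proof.* Replace $z$ by $T_i^xz$ and average over $x\in[N]$. Insert the splitting of $f$ and apply Cauchy–Schwarz twice. ∎

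The goal of this section is the following theorem. Its bounds do not depend on the system.

**Theorem 3.3 (Factorisation of covariant fields).** *Let $\varepsilon>0$, and let $K$ be a covariant field with every $K_t$ positive semidefinite. There is a tiling of $[N]^n$, and on each tile there are $R$-covariant sections $f_1,\dots,f_J$ with $R$ and $J$ tame, such that*
$$\mathbb E_t\Big\|K_t-\sum_jf_j(\cdot\,;t)\otimes\overline{f_j(\cdot\,;t)}\Big\|_2\le\varepsilon .$$

Approximants are taken to be zero off the tiles. For $n=0$ the theorem follows from the spectral theorem, because $\operatorname{tr}K\le1$. For $n\ge1$ it follows by induction: apply Proposition 3.5, and then apply Proposition 3.8 to each resulting summand in turn, with a sufficiently small error.

### 3.2. Covariant scalars are locally constant

The following proof uses a simple case of the concatenation phenomenon of Tao and Ziegler [24].

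**Proposition 3.4.** *Let $\varepsilon>0$ and let $g$ be a covariant scalar. There is a tiling of $[N]^n$ such that $g$ is within $\varepsilon$ in $L^2$ of a function that is constant on each tile.*

*Proof.* Suppose that $g_0=(g-\mathbb Eg)/2$ satisfies $\|g_0\|_2\ge\varepsilon/4$. Averaging a splitting over $x$ shows that, in each variable separately, $g_0$ agrees on $[N]$ with a convolution of $O(1)$-bounded functions on $\mathbb Z/4N\mathbb Z$.

Multiply $g_0$ by a product of trapezoidal cutoffs supported in $[N]$. This gives $g_1$ on $(\mathbb Z/4N\mathbb Z)^n$ with $\|g_1\|_2\gg\varepsilon$. In each variable separately, $g_1$ has Fourier $\ell^1$ norm at most $\varepsilon^{-O(1)}$.

For subgroups $H_1,\dots,H_m$, let $\|\cdot\|_{H_1,\dots,H_m}$ be the box norm whose $j$th difference is averaged over $H_j$. Then
$$\|g_1\|_{H_1,\dots,H_m}^{2^m}=\mathbb E_{h_2,\dots,h_m}\|u_h\|_2^2,$$
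where $u_h$ is the average of the $H_1$-translates of $\Delta_{h_2}\cdots\Delta_{h_m}g_1$. This function also has Fourier $\ell^1$ norm $\varepsilon^{-O(1)}$ in each variable.

Let $E_i$ be the $i$th coordinate subgroup and $H'=H_1+E_i$. By Hölder's inequality on the Fourier side, the $H_1$-invariance of $u_h$, and the triangle inequality,
$$\varepsilon^{O(1)}\|u_h\|_2^6\le\|u_h\|^4_{E_i,E_i}=\|u_h\|_{H',H'}^4\le\|\Delta_{h_2}\cdots\Delta_{h_m}g_1\|^4_{H',H'}.$$
We may therefore replace any $H_j$ by two copies of $H_j+E_i$ at polynomial cost. Starting from $\|g_1\|_{\{0\}}=\|g_1\|_2$, we reach $\|g_1\|_{U^{2^n}}\ge\varepsilon^{O(1)}$.

The map $t\mapsto\sum_i(4N)^{i-1}t_i$ is a Freiman isomorphism on $[N]^n$. Theorem 2.3 and Lemma 2.4 now give a tiling for which the tile means of $g_0$ are substantial on average in absolute value. The mean square of the tile means of $g$ thus increases by a substantial amount.

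Repeat this on every tile where $g$ has standard deviation at least $\varepsilon/2$, for as long as these tiles form a proportion at least $\varepsilon^2/2$. The process stops after tamely many rounds. ∎

### 3.3. Separating the eigenvalues

**Proposition 3.5 (Decomposition into fields of rank one).** *Assume Theorem 3.3 for $n-1$, and let $K$ and $\varepsilon$ be as in that theorem. There is a tiling, and on each tile there are tamely many almost covariant fields $\rho^{k}$, such that every $\rho^k_t$ is positive semidefinite of rank at most one and $\mathbb E_t\|K_t-\sum_k\rho^k_t\|_2\le\varepsilon$.*

*Proof.* It suffices to obtain the error $O(\sqrt\varepsilon)$.

*Step 1: auxiliary operators.* Write $t=(t',s)$ and $T=T_n$, suppress $t'$, and put $K_s=0$ for $s\notin[N]$. Let $\circ$ denote the entrywise product and $[v]$ multiplication by $v$. Define
$$K_u^{(r)}(z,z')=\overline{K_u(T^rz,T^rz')},\qquad H_r=\mathbb E_{u\in[N]}\,K_{u+r}\circ K_u^{(r)}.$$
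By the Schur product theorem, $H_r$ is positive semidefinite. For fixed $r$ it is covariant in $t'$. For fixed $u$, the field $(t',s)\mapsto H_{s-u}$ is $2$-covariant, because for $x\in[N]$
$$H_{y-x}(T^xz,T^xz')=\frac1N\sum_{w\in[2N]}K_{w-x}(T^xz,T^xz')\,\overline{K_{w-y}(T^yz,T^yz')}.$$

For $s,u\in[N]$, $r=s-u$ and $v\in L^2(X)$, let
$$S_v=H_r^{1/2}\,[v]\,(K_u^{(r)})^{1/2},\qquad U_t(v)=\mathbb E_u\|S_v\|_2^2=\mathbb E_u\big\langle H_r,(v\otimes\bar v)\circ K_u^{(r)}\big\rangle .$$
The trace norm of $S_v$ is at most $\|v\|_2$. Hence $U_t^{1/2}$ is a semi-norm bounded by $\|\cdot\|_2$.

Let $\gamma=c\varepsilon^{20}$ for a small constant $c$. We claim that for all but a proportion $\varepsilon$ of $t$,
$$v\otimes\bar v\le K_t\ \text{ and }\ \|v\|_2\ge\varepsilon/2\quad\Longrightarrow\quad U_t(v)\ge\gamma. \tag{3.1}$$
Otherwise, choose a counterexample $v_t$ where one exists and put $v_t=0$ elsewhere. Then $P_t=v_t\otimes\bar v_t$ satisfies $\langle P,K\rangle\gg\varepsilon^5$. Since $P_t\le K_t$, the Schur product theorem and Lemma 3.2 give
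$$\gamma>\mathbb E_tU_t(v_t)\ge\mathbb E_{t'}\frac1N\sum_r\big\|\mathbb E_uP_{u+r}\circ P_u^{(r)}\big\|_2^2\gg\varepsilon^{20}.$$
This is a contradiction if $c$ is small.

*Step 2: a random field that distinguishes vectors.* Let $v,v'$ be orthonormal, $S=S_v$ and $S'=S_{v'}$. Hölder's inequality for singular values gives the inequality in
$$\|S\|_2^6\le\|S^*S\|_2^2=\langle S^*S,\ S^*S-S'^*S'\rangle+\|SS'^*\|_2^2.$$
Put $B=[v]^*H_r[v]-[v']^*H_r[v']$ and $B'=[v]K_u^{(r)}[v']^*$. Both have Hilbert–Schmidt norm at most $2$. Averaging over $u$ and applying Cauchy–Schwarz,
$$U_t(v)^6\ll\mathbb E_u\Big(\operatorname{tr}\big(BK_u^{(r)}BK_u^{(r)}\big)+\operatorname{tr}\big(B'H_rB'^*H_r\big)\Big). \tag{3.2}$$

Suppose we are given a tiling in $t'$, and let $\xi=\varepsilon\gamma^6$. Define a random field $Y$ by one of the following two procedures, each used with probability $1/2$.

* Choose $u\in[N]$ uniformly. Apply Theorem 3.3 with error $\xi$ to $t'\mapsto K_u$ on each tile. Choose $j,l\in[J]$ uniformly and put
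$$Y_t(z,z')=R^{-2}f_j(T^{s-u}z)\,H_{s-u}(z,z')\,\overline{f_l(T^{s-u}z')}.$$
* Choose $r\in[-N,N]$ uniformly. Do the same with $t'\mapsto H_r$ and put
$$Y_t(z,z')=R^{-2}f_j(z)\,K_{s-r}(T^rz,T^rz')\,\overline{f_l(z')}.$$

Let $V$ be chosen uniformly from $\pm(Y+Y^*)/2$ and $\pm(Y-Y^*)/2i$. Let $\operatorname{spr}V_t$ be the difference between the larger and the smaller eigenvalue of the compression of $V_t$ to the span of $v$ and $v'$.

Replace $K_u$ and $H_r$ by their approximations where they appear explicitly in (3.2). The first trace becomes $R^4\sum_{j,l}|\langle Y_tv,v\rangle-\langle Y_tv',v'\rangle|^2$, with $Y$ from the first procedure. The second becomes $R^4\sum_{j,l}|\langle Y_tv,v'\rangle|^2$, with $Y$ from the second. Therefore
$$U_t(v)^6\ll J^2R^4\,\mathbb E\operatorname{spr}V_t+\eta_t,$$
where $\eta_t$ is independent of $v,v'$ and $\mathbb E_t\eta_t\ll\xi$. It follows that there is a substantial $\kappa$ such that, for all but a proportion $O(\varepsilon)$ of $t$ and for all orthonormal $v,v'$,
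$$U_t(v)\ge\gamma/16\quad\Longrightarrow\quad\mathbb E\operatorname{spr}V_t\ge4\kappa. \tag{3.3}$$

*Step 3: a random walk.* Let $D=\lceil2/\varepsilon\rceil$, $\nu=\gamma/4$, $m=\lceil(D^2/\kappa\varepsilon)^2\rceil$ and $\beta=\nu/\sqrt m$. Draw $V^1,\d,V^m$ successively, each time refining the current tiling in $t'$. Put
$$M^j=K+\beta(V^1+\dots+V^j).$$
The increments are conditionally symmetric, so $\mathbb E\|M^j_t-K_t\|_2^2\le\nu^2$.

Call $(t,j)$ *typical* if (3.1) holds, (3.3) holds for the next increment, and $\|M^j_t-K_t\|_2\le\sqrt\nu$. For random $t$ this has probability $1-O(\varepsilon)$. List eigenvalues in decreasing order. Call $(t,j)$ *degenerate* if $M^j_t$ has eigenvalues with $\lambda_k\ge\varepsilon$ and $\lambda_k-\lambda_{k+1}<\beta\kappa$.

Suppose that $(t,j)$ is typical and degenerate, with corresponding eigenvectors $v,v'$. Then $k\le D$, since $\operatorname{tr}K_t\le1$. Moreover $\|K_tv-\lambda_kv\|_2\le\sqrt\nu$, and $K_tv$ satisfies the hypotheses of (3.1). Hence $U_t(v)\ge\gamma/16$.

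The function $\sigma_k=\lambda_1+\dots+\lambda_k$ is the largest trace of a compression to a $k$-dimensional subspace, so it is convex. Test it on the first $k-1$ eigenvectors together with a vector in the span of $v,v'$. Writing $M=M^j_t$ and $V=V^{j+1}_t$, we obtain
$$\sigma_k(M+\beta V)+\sigma_k(M-\beta V)\ge2\sigma_k(M)-2\beta\kappa+\beta\operatorname{spr}V.$$

Thus the expectation of $\sum_{k\le D}\sigma_k$ never decreases, and it increases by at least $\beta\kappa$ at a typical degenerate step. Its total increase is at most $D^2\nu$. For random $t$ and $j<m$, the probability of being typical and degenerate is therefore at most $D^2/(\kappa\sqrt m)\le\varepsilon$.

Fix $j$ and an outcome $M=M^j$ for which $\mathbb E_t\|M_t-K_t\|_2\ll\varepsilon$ and all but a proportion $O(\varepsilon)$ of $t$ are typical and non-degenerate. Extend the tiles in $t'$ to tiles in $t$. Discard those on which one of the conditions $s-r\in[N]$ from the second procedure is not constant. On every remaining tile, $M$ is tamely covariant.

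*Step 4: spectral projections.* Let $\Psi$ be continuous and piecewise linear, zero outside $[2\varepsilon,3]$ and equal to the identity on $[3\varepsilon,2]$. Use a piecewise linear partition of unity to write $\Psi=\sum_k\psi_k$, with supports of length at most $\beta\kappa/4$. Let $\tilde\psi_k$ be a trapezoid equal to $1$ on the support of $\psi_k$ and supported on an interval of length $\beta\kappa/2$. Let $\chi$ be piecewise linear, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
$$\rho^k_t=\chi\big(\operatorname{tr}\tilde\psi_k(M_t)\big)\,\psi_k(M_t).$$
This is positive semidefinite of rank at most one for every $t$.

Write $\psi_k(M)=M\,g(M)\,M$ with $g$ Lipschitz. If $g$ is replaced by a polynomial within $\zeta$ of it on the spectrum, every entry changes by at most $\zeta\|M\|_\infty^2$. Bernstein polynomials achieve this with tame degree and coefficients. Treating $\tilde\psi_k$ and $\chi$ likewise shows that $\rho^k$ is almost covariant.

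At a non-degenerate $t$ we have $\sum_k\rho^k_t=\Psi(M_t)$. Lipschitz functions of Hermitian operators are Lipschitz in the Hilbert–Schmidt norm, so
$$\|\Psi(M_t)-K_t\|_2\le3\|M_t-K_t\|_2+\sqrt{3\varepsilon}.$$
At the other $t$, use $\|\sum_k\rho^k_t\|_2\le\|M_t\|_2$. ∎

### 3.4. Choosing the phases

We need two lemmas, which are proved in the appendices. For $w\ge1$ and $\theta\in\mathbb T$, let $|\theta|_w=\min(1,w\|\theta\|)$.

In the first lemma, $u\approx v$ means that $\mathbb E|u-v|_w=O(\zeta)$ when all free variables range over the integers in $[-cL,cL]$. The constant $c>0$ may decrease from one occurrence to the next, and $L$ exceeds a constant.

**Lemma 3.6 (Integrating approximate second differences).** *Suppose that the functions $\theta_i(t;h,k)\in\mathbb T$, where $t\in\mathbb Z^n$ and $h,k\in\mathbb Z$, satisfy*

1. $\theta_i(t;h+h',k)\approx\theta_i(t;h,k)+\theta_i(t+he_i;h',k)$;
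2. $\theta_i(t;h,k+k')\approx\theta_i(t;h,k)+\theta_i(t+ke_i;h,k')$;
3. $\nabla_{h'e_j}\nabla_{k'e_j}\theta_i(t;h,k)\approx\nabla_{he_i}\nabla_{ke_i}\theta_j(t;h',k')$ *for $i\ne j$.*

*Then there is $\varphi:\mathbb Z^n\to\mathbb T$ with $\theta_i(t;h,k)\approx\nabla_{he_i}\nabla_{ke_i}\varphi(t)$ for all $i\in[n]$. The constants do not depend on $w$.*

**Lemma 3.7 (Covariance in all directions at once).** *Let $\varepsilon>0$ and let $f$ be a $1$-bounded section on $X\times[L]^n$. Suppose that for each $i$ there is a function $h_i$ with*
$$\mathbb E_{z,t}\,\mathbb E_{x\in[L]}|f(T_i^xz;t)-h_i(z,x,t)|\le\zeta .$$
*Suppose also that, for every $\eta>0$, the function $h_i$ is uniformly within $\eta$ of a tame multiple of a function that is split in $(x,t_i)$ for all $z,t_{-i}$. Here tameness is in terms of $\eta$ and $\varepsilon$ only.*

*If $\zeta$ is sufficiently small, then $f$ is within $\varepsilon$ in $L^2$ of a tamely covariant section.*

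**Proposition 3.8 (Fields of rank one factorise locally).** *Let $\varepsilon>0$, and let $\rho$ be an almost covariant field with every $\rho_t$ positive semidefinite of rank at most one. There is a tiling, and on each tile a tamely covariant section $f$, such that $\mathbb E_t\|\rho_t-f_t\otimes\bar f_t\|_2\le\varepsilon$.*

*Proof.* After scaling, write $\rho_t=d_t\otimes\bar d_t$ with $|d|\le1$. Call a tile *settled* if, for some phases $\varphi(t)$, the section $d\,e(-\varphi)$ is within $\varepsilon$ in $L^2$ of a tamely covariant section on that tile. A tile with $\|d\|_2<\varepsilon$ is settled.

Assuming $\|d\|_2\ge\varepsilon$, we shall find a tiling in which a substantial proportion of tiles are settled. Repeating this tamely many times on the unsettled tiles proves the proposition with error $O(\varepsilon)$, which suffices.

*Step 1: many large box averages.* For $x,y\in\mathbb Z^n$, put $T^x=\prod_iT_i^{x_i}$ and $t=y-x$. Let $D(z;x,y)=d(T^xz;y-x)$, which is zero unless $t\in[N]^n$. For a function $G$ of $(x_i,y_i)$ and other variables, let
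$$\square_iG=\prod_{a,b\in\{0,1\}}\mathcal C^{a+b}G(x_i^a,y_i^b),\qquad\text{and define}\qquad Q_i=\mathbb E_z\,\square_iD .$$
For $j\ne i$, the quantity $Q_i$ depends on $(x_j,y_j)$ only through $t_j$. It is unchanged if its four variables with index $i$ are shifted by the same integer. In the averages below, $x$-variables range over $[N]$ and $y$-variables over $[2N]$.

Let $\Pi_0=1$. Let $\Pi_j$ be the product of $|Q_i|^2$ over all $i\le j$ and over all substitutions of pairs $(x_l^a,y_l^b)$ for $(x_l,y_l)$, where $l\le j$ and $l\ne i$. We show by induction that $\mathbb E\,\Pi_j$ is substantial.

Fix the variables with index at most $j$. Let $g$ be $\Pi_j$ times the tensor product of the $4^j$ fields $\rho_t$ obtained by substituting in all of the first $j$ coordinates. This section is almost covariant in $t_{j+1},\dots,t_n$, because $|Q_i|^2$ is an average of products of translates of $\rho$. We have $|Q_i|^2\le\|\rho_t\|_2$ for each $t$ occurring in $Q_i$, so $\|g\|_2$ is substantial on average. For $j=0$ this follows from $\|d\|_2\ge\varepsilon$.

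Now apply Lemma 3.2 in direction $j+1$ to $g$ and a covariant approximant of it. The average of the right-hand side is exactly $\mathbb E\,\Pi_{j+1}$, which completes the induction.

A *frame* consists of two independent copies of each of the $4n$ variables $x_i^a,y_i^b$. By $4n$ applications of Cauchy–Schwarz, the product of $\Pi_n$ over all choices of copies has substantial mean. Hence there is a substantial $\kappa$ such that, for a proportion $\kappa$ of frames, every $Q_i$ that can be formed from the frame has modulus at least $\kappa$.

*Step 2: products that do not depend on the phases.* Consider the following functions of a frame, for all choices of indices and copies:

* (a) $|Q_i|^2$;
* (b) the fourfold product of $Q_i$ over both copies of $y_i^0$ and both copies of $y_i^1$, with alternating conjugation, and the same product with $x$ in place of $y$;
* (c) $\square_jQ_i\cdot\overline{\square_iQ_j}$ for $i\ne j$.

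In each of these, every $D(\cdot\,;x,y)$ occurs as often as its conjugate. Each is therefore an average of a product of factors $\rho(T^xz,T^xz';y-x)$.

Cut the space of frames into small cubes on which all the conditions $y_i^b-x_i^a\in[N]$ are constant. On a cube where they all hold, each of (a)–(c) is an almost covariant scalar. Indeed, add $s$ to one variable with index $i$. Then add $r$ to all variables with index $i$, which does not change the value. Each factor now either depends only on $r$, or is uniformly approximable by tame multiples of split functions of $(r,s)$.

Let $\zeta$ be sufficiently small. By Proposition 3.4, we can tile the space of frames so that, on all but a proportion $\zeta$ of the tiles in these cubes, each of (a)–(c) is within $\zeta$ of a constant in $L^1$. Call such a tile *good* if the constants for (a) are all at least $\kappa^2/2$. Good tiles form a proportion at least $\kappa/2$, however small $\zeta$ is.

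*Step 3: solving for the phases.* Consider a good tile of side $L$. Rescale it, placing the origin at any point of the concentric cube of half the side. Below, $\approx$ is taken with $w=1$ and with $\zeta$ multiplied by a tame factor independent of $\zeta$.

Let $\vartheta_i\in\mathbb T$ be the argument of $Q_i$, formed from first copies and with $(x_j,y_j)=(x_j^0,y_j^0)$ for $j\ne i$. Write $\partial_u$ for a difference in the variable $u$ with a random step. The arguments of (b) and (c) are close to constants. Taking differences leaves only those terms that involve all of the differenced variables, so
$$\partial_{y_i^0}\partial_{y_i^1}\vartheta_i\approx0,\qquad\partial_{x_i^0}\partial_{x_i^1}\vartheta_i\approx0,\qquad\partial_{x_i^0}\partial_{y_i^0}\partial_{x_j^0}\partial_{y_j^0}(\vartheta_i-\vartheta_j)\approx0. \tag{3.4}$$

Displaying only the arguments $(x_i^0,y_i^0)$, set
$$\Theta_i=\vartheta_i(x,x+t_i)-\vartheta_i(x-h,x+t_i)-\vartheta_i(x,x+t_i+k)+\vartheta_i(x-h,x+t_i+k).$$
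By the first two relations in (3.4), $\Theta_i$ is approximately independent of $x_i^1$ and $y_i^1$. It is exactly invariant under a common shift of $x,x_i^1,y_i^1$, so it is also approximately independent of $x$. Thus $\Theta_i\approx\theta_i(t;h,k)$ for some function $\theta_i$.

Conditions 1 and 2 of Lemma 3.6 follow by telescoping, and condition 3 is the last relation in (3.4). Let $\varphi$ be given by that lemma.

Fix typical values of $x_i^1,y_i^1$. The mixed difference of $\vartheta_i(x,y)-\varphi(t)$ in $x$ and $y$ is approximately zero, where $t_i=y-x$. Fixing a typical base point gives
$$\vartheta_i(x,y)\approx a(x)+b(y)+\varphi(t),$$
where $a$ and $b$ may depend on $t_{-i}$. Also $|Q_i|$ is close to a constant $\mu_i\gg\kappa$. Consequently $D\,e(-\varphi)$ is within a tame multiple of $\zeta$, in $L^1$, of
$$h_i=\mu_i^{-1}e\big(a(x)+b(y)\big)\,D\,\overline{Q_i}.$$
Suppressing the other coordinates, we have
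$$D(z;x,y)\overline{Q_i}=\mathbb E_{z'}\,\rho(T_i^xz,T_i^xz';y-x)\,D(z';x,y_i^1)\,D(z';x_i^1,y)\,\overline{D(z';x_i^1,y_i^1)}.$$
So $h_i$ satisfies the hypothesis of Lemma 3.7, with bounds independent of $\zeta$. For sufficiently small $\zeta$, every cube of side $\lfloor cL\rfloor$ in the rescaled variable $t$ that contains the origin is therefore settled.

*Step 4: returning to $[N]^n$.* Fix at random all variables of the frame except the first copies of $y_1^0,\dots,y_n^0$. For some choice, the slices of the tiles form a tiling in $t=y^0-x^0\in[N]^n$, and a substantial proportion of points lie in the middle cubes of good tiles. Cut each slice of side $L$ into cubes of side $\lfloor cL\rfloor$. By Step 3, a substantial proportion of them are settled. ∎

This completes the proof of Theorem 3.3.

## 4. Proving the local inverse theorem

We first apply Theorem 3.3 repeatedly to functions of a single base variable.

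**Proposition 4.1 (Repeated integration).** *Let $m_1,\dots,m_n$ be fixed non-zero integers. Let $P:[N]^{1+n}\to\mathbb C$ be $1$-bounded with $\|P\|_2\ge\delta$. Suppose that, for all $i$ and $t_{-i}$, the function $P(x,t)$ is a convex combination of functions $a(x)b(x+m_it_i)$ with $|a|,|b|\le1$.*

*Then there is a tiling such that, on a substantial proportion of tiles, there are $1$-bounded $a,g_1,\dots,g_n$ for which*
$$\Big|\mathbb E_{x,t}\,P(x,t)\,a(x)\prod_{i=1}^ng_i(x+m_it_i,\,t_1,\dots,t_{i-1})\Big|$$
*is substantial.*

*Proof.* For $n=0$, take $a=\bar P$. Otherwise let $X=\mathbb Z/M\mathbb Z$ with $M=4N\max_i|m_i|$, let $T_ix=x+m_i$, and write $t=(t',s)$. Define
$$k_{t'}(x,x+m_ns)=P(x,t',s)\qquad(x,s\in[N]),$$
and let all other entries of $k_{t'}$ be zero. This is a covariant field on $[N]^{n-1}$.

Inserting the decomposition for $i=n$ into $\langle P,P\rangle$ gives $\mathbb E_{t'}\|k_{t'}\|_{\rm op}\gg\delta^2$. Hence $K=kk^*$ satisfies $\|K\|_2^2\gg\delta^8$.

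Apply Theorem 3.3 to $K$, and take the inner product of $K$ with its approximant. On a substantial proportion of tiles we find a covariant $f$ such that $g=k^*f$ has substantial $L^2$ norm. The section
$$P'(x,t')=(k_{t'}g_{t'})(x)=\frac NM\,\mathbb E_s\,P(x,t',s)\,g(x+m_ns;t')$$
is covariant, and $\|P'\|_2\ge\langle P',f\rangle=\|g\|_2^2$.

Tile the range of $x$ by progressions matching the tile in $t'$. On a substantial proportion of the resulting grids, $P'$ has substantial $L^2$ norm. After rescaling, $P'/\max_i|m_i|$ satisfies the hypothesis for $n-1$, as one sees by treating each residue class modulo $m_i$ separately.

Apply the inductive hypothesis and substitute the formula for $P'$. Finally, tile the range of $s$ by matching progressions and take $g_n=g$. ∎

*Proof of Theorem 1.6.* We use induction on $k$. For $k=2$, fix the best value of the corner $p'=p+h_1v_1+h_2v_2$ in Definition 1.5. Then $F(p+h_iv_i)$ depends only on $\ell_i(p)$. The condition $p-p'\in\mathbb Zv_1+\mathbb Zv_2$ is the conjunction of a condition on $\ell_1(p)$ and one on $\ell_2(p)$. This gives correlation $\gg\delta^4$ on the whole grid.

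For the inductive step, name the directions $v_0,\dots,v_n$, where $n\ge2$. We may assume that they are primitive. Indeed, split $[N]^2$ into grids of a suitable constant step and use the triangle inequality. On each of these grids the norm becomes a constant multiple of the norm along the primitive vectors.

Let $\ell$ be a primitive integer form vanishing on $v_0$, let $m_i=\ell(v_i)\ne0$, and put
$$P(x,t)=\frac1N\sum_{p:\ \ell(p)=x}\Delta_{t_1v_1}\cdots\Delta_{t_nv_n}F(p).$$
This is supported on a cube of side $O(N)$, on which $\|P\|_2^2\gg\delta^{2^{n+1}}$.

Fix $i$ and $t_{-i}$, and split the sum according to the coset of $\mathbb Zv_i$ containing $p$. There are $O(N)$ relevant cosets, and $\ell$ is injective on each. Each coset contributes a term $N^{-1}b(x)\overline{b(x+m_it_i)}$ with $|b|\le1$. Thus Proposition 4.1 applies to a constant multiple of $P$.

Call the tiles on which it gives a correlation good. Choose $t^*$ so that the slices at $t=t^*$ tile the range of $x$, with good tiles contributing a substantial proportion. If a slice $I$ has step $q$ and length $L$, tile $\ell^{-1}(I)\cap[N]^2$ by grids $\Gamma$ of step $q$ and side $\lfloor\sqrt L\rfloor$. Together these grids tile $[N]^2$.

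Cut the range of $t$ in each good tile into grids of the same step and side. By averaging, for a substantial proportion of the $\Gamma$ there is such a grid $\Gamma'$ for which
$$\Big|\mathbb E_{p\in\Gamma}\mathbb E_{t\in\Gamma'}\,\Delta_{t_1v_1}\cdots\Delta_{t_nv_n}F(p)\,a(\ell(p))\prod_ig_i(\ell(p)+m_it_i,t_1,\dots,t_{i-1})\Big|$$
is substantial.

Every factor other than $F(p)a(\ell(p))$ is invariant under $(p,t)\mapsto(p+qv_i,t-qe_i)$ for some $i\ge1$. By Lemma 2.2, the function $F\cdot(a\circ\ell)$ has substantial norm along $v_1,\dots,v_n$ on $\Gamma$. Applying the inductive hypothesis on each such $\Gamma$ completes the proof. ∎

## 5. Proving the density theorem

### 5.1. Preparing a regularity lemma

Write $W=\{w_0,\dots,w_k\}$. By adding points we may assume $k\ge2$. Choose primitive integer forms $\ell_1,\dots,\ell_r$, one vanishing on each direction determined by two points of $W$, and let $s=r(k+1)$.

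Let $\|\cdot\|_{(j)}$ be the directional norm along the vectors $w_l-w_j$, $l\ne j$. These vectors are pairwise independent because no three points of $W$ are collinear.

**Definition 5.1 (Factors and atoms).** A *factor of complexity $m$* on $[L]^2$ is a tuple $\mathcal B=(\chi_1,\dots,\chi_r)$ of colourings $\chi_i:\mathbb Z\to[m]$. Its *atoms* are the level sets of
$$\chi(p)=\big(\chi_1(\ell_1(p)),\dots,\chi_r(\ell_r(p))\big).$$
Let $\pi_{i,c}$ be the proportion of $p\in[L]^2$ with $\chi_i(\ell_i(p))=c$, and let $I_i$ be the smallest interval containing $\ell_i([L]^2)$. The factor is *$\xi$-uniform* if $\|(1_{\chi_i=c}-\pi_{i,c})1_{I_i}\|_{U^s}\le\xi$ for all $i$ and $c$.

Uniformity of a factor plays the part that high rank plays in [25], and the next statement corresponds to [25, Proposition 4.2].

**Proposition 5.2 (Local regularity lemma).** *Let $\eta\in(0,1/2)$, let $C_0$ be a constant, and let $A\subseteq[N]^2$. There are a tame $m$, a tiling, and a factor $\mathcal B$ of complexity $m$ on each tile, such that on all but a proportion $2\eta$ of tiles*

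1. *$\mathcal B$ is $(\eta/m)^{C_0}$-uniform;*
2. *$\|1_A-\mathbb E(1_A|\mathcal B)\|_{(j)}\le\eta$ for $0\le j\le k$.*

*Proof.* We first show that, for any fixed $m$, condition 1 can be achieved on all but a proportion $\eta$ of tiles by refining the tiling alone.

Suppose it fails on a tile of side $L$ for $h=1_{\chi_i=c}-\pi_{i,c}$. By Theorem 2.3, $h$ correlates with a nilsequence on $I_i$. It then also does so on a short subinterval of substantial relative length, away from the ends of $I_i$. Over that subinterval the fibres of $\ell_i$ have nearly equal size, which is a substantial multiple of $L$.

Lemma 2.4 now gives a tiling for which the tile means of $h\circ\ell_i$ are substantial on average in absolute value. The average of $\sum_{i,c}\pi_{i,c}^2\le r$ therefore increases by a substantial amount. This can happen only tamely many times.

Now suppose that condition 2 fails on a proportion at least $\eta$ of tiles, and apply Theorem 1.6 on each of them. At the cost of a factor $4^k$, multilinearity lets us take the functions $a_i$ to be indicator functions. Add them to the colourings on the new tiles, which at most doubles the number of colours. By Pythagoras' theorem, the average of $\|\mathbb E(1_A|\mathcal B)\|_2^2$ increases by a substantial amount $\kappa$ depending only on $\eta$.

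Start from the trivial factor and alternate the two steps, with $m=2^{\lceil1/\kappa\rceil}$ throughout. The process ends after at most $\lceil 1/\kappa\rceil$ rounds. ∎

### 5.2. Proof of Theorem 1.3

Apply Proposition 5.2 with $\eta$ a large power of $\alpha$ and with $C_0$ large. Choose a tile that satisfies both conditions and on which $A$ has density at least $\alpha/2$. Identify it with $[L]^2$, and write $\mathbb E(1_A|\mathcal B)=\Psi\circ\chi$ with $\Psi:[m]^r\to[0,1]$.

Let $\Omega$ be the set of $(p,d)$ with $d\ge1$ and $p+dW\subseteq[L]^2$. It consists of the lattice points of a convex set, and $|\Omega|\gg L^3$. The point $p+dw_l$ is invariant under translation of $(p,d)$ by $(w_l,-1)$. Hence Lemma 2.2 and condition 2 give
$$\mathbb E_{(p,d)\in\Omega}\prod_j1_A(p+dw_j)=\mathbb E_{(p,d)\in\Omega}\prod_j\Psi\big(\chi(p+dw_j)\big)+O(\eta^c).$$

The right-hand side depends on the colours of the forms $\ell_i(p)+dy$, where $i\le r$ and $y\in\ell_i(W)$. There are at most $s$ of these forms, and no two are proportional. Expand over the at most $m^s$ assignments of colours. By Lemma 2.2 and condition 1, each indicator $1_{\chi_i=c}$ may be replaced by $\pi_{i,c}$, with total error $O(\eta)$. The average becomes
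$$\mathbb E\prod_{j=0}^k\Psi\big(Z_{1,\ell_1(w_j)},\dots,Z_{r,\ell_r(w_j)}\big)+O(\eta^c), \tag{5.1}$$
where the $Z_{i,y}$ are independent and $\mathbb P(Z_{i,y}=c)=\pi_{i,c}$. The same argument for a single point shows that $\Psi$ has mean at least $\alpha/4$ under the product of these laws.

The $k+1$ index tuples in (5.1) are distinct, and $0\le\Psi\le1$. The main term is therefore at least
$$\mathbb E\prod_{y_1\in\ell_1(W)}\cdots\prod_{y_r\in\ell_r(W)}\Psi(Z_{1,y_1},\dots,Z_{r,y_r})\ge(\alpha/4)^{(k+1)^r},$$
by $r$ applications of Jensen's inequality. This dominates the error term. The tile has side at least $N^c$ with $1/c$ tame in $\alpha$, so Theorem 1.3 follows. Corollary 1.4 is immediate. ∎

## Appendix A. Proof of Lemma 3.6

We combine the self-correction argument of Blum, Luby and Rubinfeld [4] with averaging of cocycles, as in Kazhdan [13]. Related stability results for compact groups appear in [1]. Since $|\cdot|_w\le1$, we may assume that $\zeta$ is smaller than a constant. All errors are linear in $\zeta$, so each step can be applied with additional parameters and then averaged over them.

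*Uniformly approximate cocycles.* Suppose that
$$\mathrm d\lambda(h,k,l)=\lambda(k,l)-\lambda(h+k,l)+\lambda(h,k+l)-\lambda(h,k)$$
has norm at most $\delta<1/10$ for all arguments in $[-cL,cL]$. We claim that on a smaller range
$$\lambda(h,k)=\mu(h)+\mu(k)-\mu(h+k)+O(\delta) \tag{A.1}$$
for some $\mu$. The small real lift $\omega$ of $\mathrm d\lambda$ satisfies
$$\omega(k,1,m)-\omega(h+k,1,m)+\omega(h,k+1,m)-\omega(h,k,1+m)+\omega(h,k,1)=0,$$
because the left-hand side is an integer of modulus less than $1$. Put $\sigma(h,k)=\mathbb E_m\omega(h,k,m)$ and $\lambda'=\lambda+\sigma$. Averaging over $m$ gives $\mathrm d\lambda'(h,k,1)=O(\delta/L)$.

Define $\mu$ recursively so that $\lambda''(h,k)=\lambda'(h,k)-\mu(h)-\mu(k)+\mu(h+k)$ vanishes at $k=1$. Then $\lambda''(h,k+1)-\lambda''(h,k)=O(\delta/L)$, which proves (A.1).

*Approximately affine functions.* Suppose that $\nabla_h\nabla_k\psi(t)\approx0$, with $t\in\mathbb Z$. For most $h$, the function $\nabla_h\psi$ is close to a constant $b(h)$. Every $h$ in a smaller range is a difference of two such values, so the same holds for all these $h$.

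The defect $b(h)+b(k)-b(h+k)$ then has a real lift $\omega(h,k)=O(\zeta/w)$, which satisfies
$$\omega(h,1)+\omega(h+1,k)=\omega(1,k)+\omega(h,k+1).$$
Averaging over $k$ shows that $b'(h)=b(h)-\mathbb E_k\omega(h,k)$ obeys $b'(h+1)=b'(h)+b'(1)+O(\zeta/(wL))$. Therefore
$$\psi(t)\approx a+bt\quad\text{for some }a,b\in\mathbb T. \tag{A.2}$$

We also have
$$a+bt\approx0\quad\Longleftrightarrow\quad|a|_w+|b|_{wL}=O(\zeta). \tag{A.3}$$
For the forward implication, write each $h\le cL$ as a difference of two typical values of $t$. This gives $\|bh\|\ll\zeta/w$ for all these $h$, and hence $\|b\|\ll\zeta/(wL)$. The bound on $a$ and the converse implication are immediate.

*The case $n=1$.* By condition 2, for a suitable $t_*$ the functions $\alpha_h(t)=\theta_1(t_*;h,t-t_*)$ satisfy $\theta_1(t;h,k)\approx\nabla_k\alpha_h(t)$. Write $u\sim v$ if $u-v\approx\lambda$ for some $\lambda$ independent of $t$. Condition 1 becomes
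$$\alpha_{h+h'}(t)\sim\alpha_h(t)+\alpha_{h'}(t+h).$$
Using this twice, we find that for *every* fixed $r$, on average over $x$ and $y$,
$$\alpha_{y+r}(t)-\alpha_{x+r}(t)\sim\alpha_{y-x}(t+x+r)\sim\alpha_y(t+r)-\alpha_x(t+r).$$
So there is $\alpha'_r$ with $\alpha_r'(t)\sim\alpha_{y+r}(t)-\alpha_y(t+r)$ on average over $y$. It follows that $\alpha'_r\sim\alpha_r$ on average over $r$, and that for every fixed $r,r'$,
$$\alpha'_r(t)+\alpha'_{r'}(t+r)-\alpha'_{r+r'}(t)\approx\lambda(r,r')$$
for some constant $\lambda(r,r')$.

Expanding $\alpha'_{r+r'+r''}$ in two ways gives $\mathrm d\lambda=O(\zeta/w)$ uniformly. By (A.1), we may subtract constants from the $\alpha'_r$ and assume $\lambda=0$. For a typical $t_0$, the function $\varphi(t_0+r)=\alpha'_r(t_0)$ then satisfies $\nabla_h\varphi\approx\alpha'_h$. Hence $\nabla_h\nabla_k\varphi\approx\theta_1$.

*The inductive step.* Write $t=(t',t_n)$. Apply the case $n=1$ to $\theta_n$ for each $t'$, obtaining $\varphi_n$. Subtract $\nabla_{he_i}\nabla_{ke_i}\varphi_n$ from every $\theta_i$. The three conditions persist, and now $\theta_n\approx0$. By condition 3 and (A.2),
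$$\theta_i(t;h,k)\approx a_i(t';h,k)+b_i(t';h,k)\,t_n\qquad(i<n).$$
By (A.3), the $a_i$ satisfy the three conditions with weight $w$, and the $b_i$ satisfy them with weight $wL$. The inductive hypothesis integrates them to functions $a(t')$ and $b(t')$. Take $\varphi=\varphi_n+a(t')+b(t')t_n$. ∎

## Appendix B. Proof of Lemma 3.7

Fix $i$ and suppress $t_{-i}$. For each $z$, define a matrix on $\ell^2(\mathbb Z)$ by
$$F(x,y)=L^{-1}f(T_i^xz;y-x)\,1_{y-x\in[L]}.$$
Its operator norm is at most $1$. For an integer $J$, let $f^\sharp(z;s)$ be $L$ times the $(0,s)$ entry of $F-F(1-F^*F)^J$, where $s\in[L]$.

This matrix is a combination of the matrices $F(F^*F)^j$ with $1\le j\le J$, and the coefficients have total modulus at most $2^J$. For $x\in[L]$, $L$ times the $(x,y)$ entry of each has the form
$$L^{-1}\sum_{u\in[2L]}a_u(x)b_u(y),\qquad|a_u|,|b_u|\le1.$$
Thus $2^{-J-1}f^\sharp$ is $1$-bounded and covariant in direction $i$.

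Put $G=F(1-F^*F)^{2J}$. Its operator norm is at most $J^{-1/2}$, and its rows have $\ell^2$ norm at most $L^{-1/2}$. Taking the squared norm of a row of $F(1-F^*F)^J$ and averaging gives
$$\|f-f^\sharp\|_2^2\le\mathbb E_{z,t_{-i}}\frac1L\sum_{x\in[L],\ y-x\in[L]}G(x,y)\,\overline{f(T_i^xz;y-x)}.$$

Cover all but a proportion $\eta^2$ of the range of summation by $\eta^{-O(1)}$ disjoint rectangles. On them, replace $f$ by $h_i$ and then by its split approximant. By Cauchy–Schwarz, this costs $O(\eta)$ plus a tame multiple of $\sqrt\zeta$. On a rectangle, each function $a(x)b(y)$ contributes $O(J^{-1/2})$. Hence $\|f-f^\sharp\|_2\le\varepsilon/2$ for small $\zeta$ and some tame $J$ independent of $\zeta$.

Finally, $f^\sharp$ is a tame combination of averages of products of at most $2J+1$ factors $f(T_i^az;s')$ and their conjugates. All of these have the same $t_{-i}$. So $f^\sharp$ inherits covariance in any other direction, up to a tame factor. It also inherits the hypothesis of the lemma in the other directions, with $\zeta$ multiplied by a tame factor.

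Normalise $f^\sharp$ and repeat the argument for each remaining direction, with a correspondingly smaller $\varepsilon$. After $n$ steps we obtain the required section. ∎

## References

[1] T. Austin, *Partial difference equations over compact Abelian groups, I: modules of solutions*, arXiv:1305.7269.

[2] T. Austin, *Pleasant extensions retaining algebraic structure, I and II*, J. Anal. Math. **125** and **126** (2015).

[3] A. Berger, *Popular differences for corners in abelian groups*, Math. Proc. Cambridge Philos. Soc. **171** (2021).

[4] M. Blum, M. Luby and R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. **47** (1993).

[5] P. Candela, D. González-Sánchez and B. Szegedy, *Spectral algorithms in higher-order Fourier analysis*, arXiv:2501.12287.

[6] H. Furstenberg and Y. Katznelson, *An ergodic Szemerédi theorem for commuting transformations*, J. Anal. Math. **34** (1978).

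[7] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. **11** (2001).

[8] W. T. Gowers, *Hypergraph regularity and the multidimensional Szemerédi theorem*, Ann. of Math. **166** (2007).

[9] R. L. Graham, *Euclidean Ramsey theory*, in Handbook of Discrete and Computational Geometry, CRC Press, 1997.

[10] B. Green and T. Tao, *Yet another proof of Szemerédi's theorem*, in An Irregular Mind, Bolyai Soc. Math. Stud. **21** (2010).

[11] B. Green and T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. **175** (2012).

[12] M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, *Quasipolynomial bounds for the corners theorem*, arXiv:2504.07006.

[13] D. Kazhdan, *On $\varepsilon$-representations*, Israel J. Math. **43** (1982).

[14] J. Leng, *Efficient equidistribution of nilsequences*, arXiv:2312.10772.

[15] J. Leng, A. Sah and M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*, arXiv:2402.17994.

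[16] M. Mandache, *A variant of the corners theorem*, Math. Proc. Cambridge Philos. Soc. **171** (2021).

[17] L. Milićević, *An inverse theorem for certain directional Gowers uniformity norms*, arXiv:2103.06354.

[18] B. Nagle, V. Rödl and M. Schacht, *The counting lemma for regular $k$-uniform hypergraphs*, Random Structures Algorithms **28** (2006); V. Rödl and J. Skokan, *Regularity lemma for $k$-uniform hypergraphs*, ibid. **25** (2004).

[19] S. Peluse, *Subsets of $\mathbb F_p^n\times\mathbb F_p^n$ without L-shaped configurations*, arXiv:2205.01295.

[20] S. Peluse, *Finite field models in arithmetic combinatorics – twenty years on*, arXiv:2312.08100.

[21] S. Prendiville, *Matrix progressions in multidimensional sets of integers*, Mathematika **61** (2015).

[22] W. M. Schmidt, *Small fractional parts of polynomials*, CBMS Regional Conference Series **32**, Amer. Math. Soc., 1977.

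[23] I. D. Shkredov, *On a generalization of Szemerédi's theorem*, Proc. London Math. Soc. **93** (2006).

[24] T. Tao and T. Ziegler, *Concatenation theorems for anti-Gowers-uniform functions and Host–Kra characteristic factors*, Discrete Anal. (2016).

[25] C. Terry and J. Wolf, *The structure of subsets of $\mathbb F_p^n$ of bounded $\mathrm{VC}_2$-dimension*, arXiv preprint, October 2025.
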